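\documentclass{llncs}
\usepackage{times,amsfonts,amssymb,amsmath,algorithmic,algorithm}

\title{Space-Efficient Name-Independent Routing\\ with Near-Optimal Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study routing in general undirected graphs with polynomially bounded weights, when each vertex can store only a constant number of words. For every fixed $\epsilon>0$ we give a routing scheme with tables and headers of $O(\log n)$ bits and worst-case stretch $O(\log^{1+\epsilon}n)$. The scheme needs no labels: vertex names and port numbers are chosen by an adversary, and the sender knows only the name of the destination. The table size is optimal. The exponent of the stretch is optimal up to $\epsilon$, since stretch $\Omega(\log n/\log\log n)$ is unavoidable even with polylogarithmic tables.
\end{abstract}

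\section{Introduction}

\subsection{Labeled Routing}
A {\em routing scheme} for a weighted graph $G=(V,E)$ on $n$ vertices stores a {\em table} at every vertex. A vertex that holds a message chooses the next edge by looking only at its table and at the {\em header} of the message. The {\em stretch} is the largest ratio between the length of a route and the distance between its endpoints. Peleg and Upfal \cite{PU89} showed that stretch $\alpha$ requires $n^{1+\Omega(1/\alpha)}$ bits in total.

In a {\em labeled} scheme the designer also gives every vertex a label, and the sender is told the label of the destination. Thorup and Zwick \cite{TZ01} obtained stretch $4k-5$ with tables of $n^{1/k}\cdot{\rm polylog}(n)$ bits. No choice of $k$ brings their tables below $\log n$ words, where a word has $\Theta(\log n)$ bits.

Elkin, Neiman and Wulff-Nilsen \cite{ENW16} investigated what is possible below this threshold. For graphs of polynomial diameter they gave a labeled scheme with $O(t)$ words per vertex and stretch $O(\sqrt t\cdot n^{2/\sqrt t}\log n)$. With a constant number of words, this stretch is polynomial in $n$.

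\subsection{Name-Independent Routing}
A labeled scheme does not explain how the sender obtains the label. In a {\em name-independent} scheme \cite{ABLP89} the vertices keep arbitrary given names, and the sender knows only the name of the destination. The tables must then hold a directory that locates every name, and a nearby name must be located without traveling far.

Awerbuch and Peleg \cite{AP90,AP92} used sparse covers to obtain stretch $O(k^2)$ with tables of about $n^{1/k}$ bits. Abraham, Gavoille and Malkhi \cite{AGM04,AGM06} improved the stretch to $O(k)$, and Chechik, Kadria, Lifshitz and Roditty \cite{CKLR26} recently improved the constants. All these table sizes carry polylogarithmic factors, which dominate when $k$ approaches $\log n$. We know of no earlier name-independent scheme for general graphs with polylogarithmic stretch and tables of $o(\log^2n)$ bits.

\subsection{Our Results}
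We show that a constant number of words per vertex suffices for nearly optimal stretch, without any labels.

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$. Every connected graph on $n$ vertices with polynomially bounded weights, arbitrary $O(\log n)$-bit names and arbitrary port numbers has a name-independent routing scheme with stretch $O(\log^{1+\epsilon}n)$, in which every table and every header has $O(\log n)$ bits.
\end{theorem}

The bounds hold for every vertex and every pair. The tables can be constructed in randomized polynomial time. The same proof gives stretch $O(\log n\cdot(\log\log n)^4)$ with tables of $O(\log n\cdot\log\log n)$ bits; see Theorem~\ref{thm:tradeoff}. In particular, the $n^{\Omega(1)}$ stretch of \cite{ENW16} for constant-size tables drops to $\log^{1+\epsilon}n$, in a more demanding model.

Neither parameter can be improved much. By \cite{PU89}, polylogarithmic tables force stretch $\Omega(\log n/\log\log n)$. For the table size, take a complete graph in which one edge $uv$ has weight 1 and all others have weight $n$. If the stretch is below $n$, the table of $u$ must determine which of its $n-1$ ports leads to $v$, so it needs $\log(n-1)$ bits.

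\subsection{Overview of Techniques}
A scheme based on sparse covers spends a word on every tree that contains a vertex, and there are several trees for each distance scale. The words are used for three purposes: names, positions in trees, and ports. We must economize on all three.

{\em Names.} For each scale $r$ we partition the graph into cells of radius $O(r\log n)$ so that, for {\em every} cell, its $r$-neighborhood is only a constant factor heavier than the cell itself. A cell can therefore store a dictionary for its entire neighborhood, and a sender consults just one dictionary per scale. The partition is a local optimum of an entropy-like potential. The dictionary does not contain the names. It maps a name to a short pointer that brings the message closer to its destination. The length of this pointer is governed by the growth of the balls around the destination, so the lengths telescope over the scales.

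{\em Positions.} The pointers refer to trees from the partitions and from covers. For Theorem~\ref{thm:main}, a vertex lies in $O(\log n/\log\log n)$ trees in all scales together. We navigate each tree, and use it as a random-access memory, with $O(\log\log n)$ bits of bookkeeping per vertex.

{\em Ports.} A vertex can remember only $O(1)$ ports. Restricting the graph to a spanner of linear size would cost another factor of $\log n$ in the stretch. Instead we grow a greedy spanner only until neighborhoods contain $\log^2n$ vertices. Such a neighborhood can store all further edges that it needs, and the loss is ${\rm poly}(\log\log n)$.

\subsection{Related Work}
For centralized path-reporting distance oracles, the question of linear space raised in \cite{ENW16} led to \cite{EP16,ES23} and to the linear-size oracle with logarithmic stretch of \cite{CZ24}. There a query may read any memory cell at unit cost, whereas a routed message must travel to what it reads. Filtser and Le \cite{FL21} gave a labeled scheme with polylogarithmic stretch whose tables have $O(1)$ words in expectation.

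Several of our ingredients have well-known sources. Searching dictionaries at increasing scales is due to \cite{AP90,AP92}. Our covers use the exponential shifts of \cite{MPX13}, with the overlap estimate used in \cite{EN17}. Telescoping of ball growth appears in \cite{FRT04}, dictionaries without keys in \cite{CKRT04,HKP09}, and rounded tree intervals in \cite{DKR15}. The greedy spanner is from \cite{ADD93}. Spreading the table of a high-degree vertex over other vertices is standard in name-independent tree routing \cite{AGM04}, and contracting small clusters to save space is used in \cite{BEG22,ES23}. The partition of Theorem~\ref{thm:partition} resembles tilings of amenable groups by F{\o}lner sets \cite{DHZ19}. Region growing \cite{AP90} gives its neighborhood bound on average over the cells.

\subsection{Organization of the Paper}
Section~\ref{sec:pre} fixes the model. Partitions and covers are constructed in Section~\ref{sec:partition}. Section~\ref{sec:ports} deals with ports and Section~\ref{sec:trees} with trees. The routing scheme is assembled in Section~\ref{sec:route}.

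\section{Preliminaries}\label{sec:pre}
Let $G=(V,E)$ be a simple connected undirected graph with weights $w(e)\in[1,n^{O(1)}]$ and shortest path metric $d_G$. We assume that $n$ exceeds a sufficiently large constant. Logarithms are to base 2, and throughout
\[
L=\lceil\log^2n\rceil,\qquad h=\lceil\log L\rceil=\Theta(\log\log n)~.
\]
We write $B(U,r)$ for the set of vertices at distance at most $r$ from a vertex or set $U$. The {\em depth} of a weighted rooted tree is the largest distance in it from the root. A {\em heap} on a sequence is the binary tree in which element $j$ is the parent of elements $2j$ and $2j+1$.

The vertices have distinct names of $O(\log n)$ bits, and the edges at a vertex $v$ are numbered by ports $1,\dots,\deg(v)$. Names and ports are part of the input. A message starts with the name of its destination in the header. At each vertex, a fixed algorithm reads the table and the header, and either delivers the message or outputs a port and a new header. Tables never change. Everything that a vertex knows, including its own name, counts toward its table.

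We describe the algorithm as a program that travels with the message and keeps its variables in the header. The {\em cost} of an operation is the length of the walk that it makes in $G$.

We use one external result. Hagerup and Tholey \cite{HT01} showed that every set of $N$ keys of $b$ bits has a minimal perfect hash function that occupies $O(N+\log b)$ bits and is evaluated in constant time on a RAM with $b$-bit words. It can be found in randomized polynomial time.

\begin{lemma}\label{lem:dict}
Let $X$ be a nonempty set of names, where $\tau\in X$ has a value of $\ell_\tau=O(\log n)$ bits. There is a string of $O(\sum_{\tau\in X}(\ell_\tau+h))$ bits that supports the following query. On a name in $X$ it returns the value of that name, and on any other name it returns the value of some member of $X$. A query reads $O(1)$ substrings of $O(\log n)$ bits and uses $O(\log n)$ bits of working space.
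\end{lemma}
\begin{proof}
Store a minimal perfect hash function for $X$, and concatenate the values in the order that it defines. Divide the values into groups of $\lceil\log n\rceil$. For every group except the first, store its starting position. For every value, store its length and its position within its group, in $O(h)$ bits. The positions of these parts take another $O(\log|X|+h)$ bits. If the hash evaluation on a name exceeds its time bound, reads out of range or returns an invalid index, use the first value.\qed
\end{proof}

\section{Partitions and Covers}\label{sec:partition}

\subsection{Cells with Light Neighborhoods}
Here the graph need not be connected, and $d$ is its metric. Each vertex has a {\em mass} $m(v)\ge1$. Let $m(U)=\sum_{v\in U}m(v)$ and $M=m(V)$.

Algorithm~\ref{alg:partition} maintains a map $\varphi:V\to V$. A vertex $z$ is a {\em center} if its {\em cell} $P_z=\varphi^{-1}(z)$ is nonempty. The {\em score} of a center $z$ at a vertex $v$ is
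\[
s_z(v)=r\ln m(P_z)-d(v,z)~.
\]

\begin{algorithm}
\caption{$\texttt{Partition}(G,m,r)$}\label{alg:partition}
\begin{algorithmic}[1]
\STATE Set $\varphi(v)=v$ for all $v$.
\LOOP
\IF{some vertex $v$ and center $z\ne\varphi(v)$ satisfy $s_z(v)\ge s_{\varphi(v)}(v)$}
\STATE $\varphi(v)\leftarrow z$. \quad /* first move */
\ELSIF{some vertex $v$ satisfies $d(v,\varphi(v))>r(2+\ln M)$}
\STATE $\varphi(v)\leftarrow v$. \quad /* second move */
\ELSIF{some center $z$ satisfies $m(B(P_z,r))>e^4\, m(P_z)$}
\STATE $\varphi(v)\leftarrow z$ for all $v\in B(P_z,r)$. \quad /* third move */
\ELSE
\STATE Return the cells.
\ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:partition}
For any weighted graph, any masses $m\ge1$ and any $r>0$, there is a partition of $V$ in which every cell $P$ is spanned by a tree of depth at most $r(2+\ln M)$ and satisfies $m(B(P,r))\le e^4\,m(P)$.
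\end{theorem}
\begin{proof}
Suppose that the first move is not available. Then $\varphi(v)$ is the unique center of highest score at $v$. Let $z=\varphi(v)$, and let $u$ lie on a shortest path from $v$ to $z$. For every other center $z'$,
\[
s_z(u)=s_z(v)+d(u,v)>s_{z'}(v)+d(u,v)\ge s_{z'}(u)~.
\]
Hence $u\in P_z$. So every center lies in its own cell, and the cell is spanned by a shortest path tree rooted at the center. It remains to show that the algorithm stops.

Let $g(x)=x\ln x$, with $g(0)=0$, and define
\[
\Phi=r\sum_zg(m(P_z))-\sum_vm(v)\,d(v,\varphi(v))~.
\]
Initially $\Phi\ge0$, and always $\Phi\le rM\ln M$. Removing mass $a$ from a cell of mass $\mu$ decreases $g$ by at most $a(1+\ln\mu)$, by convexity. Adding mass $a\ge1$ to a cell of mass $\mu>0$ increases $g$ by at least $a(1+\ln\mu)+1/(2M)$, because $g''\ge1/M$ on $(0,M]$. This increase is also at least $a\ln(\mu+a)$.

The first move therefore increases $\Phi$ by at least
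\[
m(v)\big(s_z(v)-s_{\varphi(v)}(v)\big)+\frac r{2M}\ \ge\ \frac r{2M}~.
\]
In the second move $v$ was not a center, and the increase is at least
\[
m(v)\big(d(v,\varphi(v))-r(1+\ln M)\big)\ge r~.
\]

For the third move let $Q=B(P_z,r)\setminus P_z$, $\mu=m(P_z)$ and $\nu=m(Q)$. Every $v\in Q$ is within distance $r$ of a vertex at which $z$ has the highest score. Scores are 1-Lipschitz, so $s_{\varphi(v)}(v)\le s_z(v)+2r$. With all quantities taken before the move, the increase is at least
\begin{align*}
&r\nu\ln(\mu+\nu)-\sum_{v\in Q}m(v)\Big(r\big(1+\ln m(P_{\varphi(v)})\big)+d(v,z)-d(v,\varphi(v))\Big)\\
&\qquad=r\nu\ln(\mu+\nu)-\sum_{v\in Q}m(v)\Big(r+r\ln\mu+s_{\varphi(v)}(v)-s_z(v)\Big)\\
&\qquad\ge r\nu\Big(\ln\frac{\mu+\nu}{\mu}-3\Big)\ \ge\ r~.
\end{align*}
Thus there are at most $2M^2\ln M$ moves.\qed
\end{proof}

\subsection{Covers with Small Total Overlap}
A vertex may lie in many clusters of one cover. With independent random choices, this cannot happen to it in many covers.

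\begin{theorem}\label{thm:cover}
Let $G_1,\dots,G_I$ be weighted graphs on $V$, where $I\le n$. Let $r_1,\dots,r_I>0$ and $\Lambda\ge4$. There are families ${\cal Z}_i$ of rooted trees in $G_i$ such that:
\begin{itemize}
\item Every tree of ${\cal Z}_i$ has depth $O(\Lambda r_i\log n)$.
\item Every ball of radius $2r_i$ in $G_i$ is contained in a tree of ${\cal Z}_i$.
\item Every vertex lies in $O(I+\log n/\log\Lambda)$ trees of all the families together.
\end{itemize}
\end{theorem}
\begin{proof}
For each $i$ and each vertex $z$, independently draw an exponential variable $\delta_z$ with mean $4\Lambda r_i$. Fix $i$, and put
\[
s_z(v)=\delta_z-d_{G_i}(v,z),\quad s(v)=\max_zs_z(v),\quad Z_z=\{v: s_z(v)\ge s(v)-4r_i\}~.
\]
The functions $s_z$ and $s$ are 1-Lipschitz. So if $z$ attains the maximum at $v$, then $B(v,2r_i)\subseteq Z_z$. Along a shortest path toward $z$, the function $s_z$ increases at rate 1. Hence every nonempty $Z_z$ is spanned by a shortest path tree rooted at $z$. Since $s\ge0$, its depth is at most $\delta_z+4r_i$. With probability at least $1-1/n$, at every level $i$ all shifts are at most $12\Lambda r_i\ln n$.

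Fix $v$, and let $X_i+1$ be the number of trees of ${\cal Z}_i$ that contain it. Condition on the $(j+1)$-st largest value $a$ among the $s_z(v)$, and on the set of $j$ vertices with larger values. These $j$ values are independent. By memorylessness, each is at most $a+4r_i$ with probability at most $1-e^{-1/\Lambda}\le1/\Lambda$. Thus $\Pr[X_i\ge j]\le\Lambda^{-j}$, and $\mathbb E[\Lambda^{X_i/2}]\le\sum_{j\ge0}\Lambda^{-j/2}\le2$. The $X_i$ are independent, so
\[
\Pr\Big[\sum_iX_i\ge k\Big]\le2^I\Lambda^{-k/2}~.
\]
This equals $n^{-2}$ for $k=2(I+2\log n)/\log\Lambda$. A union bound over $v$ finishes the proof.\qed
\end{proof}

\section{Storing Few Ports}\label{sec:ports}
We replace $G$ by a graph in which any moderately sparse set of edges can be stored with $O(1)$ words per vertex. A {\em ticket} from $x$ to $y$ is a string of $O(\log n)$ bits that, when placed in the header at $x$, takes the message to $y$.

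\begin{theorem}\label{thm:ports}
There is a connected weighted multigraph $G^*$ on $V$ with the following properties.
\begin{enumerate}
\item Every weight in $G^*$ is a weight in $G$, and $d_{G^*}\le(4h+3)\,d_G$.
\item Let $F$ be a subgraph of $G^*$ that has an orientation with out-degree at most $L$. Every edge $e$ of $F$ can be given a {\em host} vertex, with at most four edges per host, so that there are tickets of cost $O(h^2)\,w(e)$ in both directions between the host and each endpoint of $e$.
\end{enumerate}
To execute tickets, every vertex stores $O(\log n)$ bits.
\end{theorem}
\begin{proof}
Scan the edges of $G$ in nondecreasing order of weight, building a subgraph $H$ that is initially empty. A vertex is {\em rich} once at least $L$ vertices are within $h$ hops of it in $H$. Some vertices will become {\em clients} of rich vertices. A vertex is {\em served} if it is rich or a client. The edge $uv$ is handled by the first rule that applies.
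\begin{itemize}
\item If both endpoints are served, $uv$ is called a {\em bridge}.
\item If one endpoint, say $v$, is rich, then $u$ becomes a client of $v$, and $uv$ is its {\em attachment}.
\item Otherwise neither endpoint is rich. Add $uv$ to $H$, unless $H$ already has a $u$--$v$ path of at most $2h$ hops.
\end{itemize}

\paragraph{The graph $H$.} Edges are added only at vertices that are not rich, so all degrees are at most $L$. All cycles have more than $2h$ edges. Suppose that a subgraph of $H$ has minimum degree at least 3, and let $uv$ be its last added edge. Before that addition, $v$ was more than $2h$ hops from $u$. So this subgraph already contained at least $2^h\ge L$ non-backtracking walks of $h$ hops from $u$. Their endpoints are distinct, so $u$ was rich, a contradiction. Thus $H$ is 2-degenerate, and each of its edges can be {\em owned} by an endpoint so that no vertex owns more than two.

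Let $e_1,e_2,\dots$ be the edges of $H$ at a vertex $x$, in scanning order. The vertex $x$ stores its port for $e_1$. The owner of $e_j$ stores a record for the pair $(x,e_j)$, containing the name of $x$, the two ports of $e_j$, and the ports at $x$ of $e_{2j}$ and $e_{2j+1}$. A message at $x$ that knows the port of $e_j$ can read this record, either locally or by a round trip over $e_j$. By descending the heap on $e_1,e_2,\dots$, it finds the port of any $e_j$ after $O(h)$ round trips over edges that are no heavier. So a hop over an edge $e$ of $H$ is described by $O(h)$ bits and costs $O(h)\,w(e)$.

\paragraph{Banks.} When $v$ becomes rich, choose a set $S(v)$ of $L$ vertices that are within $h$ hops of it at that time. If $S(v)$ is disjoint from all earlier banks, declare it a {\em bank} with {\em leader} $v$, and put $b(v)=v$. Otherwise let $b(v)$ be the leader of an earlier bank that meets $S(v)$. Vertices that become rich together are treated in any order.

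When a vertex $u$ first becomes served, define $a(u)=b(u)$ if it is rich, and $a(u)=b(v)$ if it is a client of $v$. From then on, $u$ is joined to $a(u)$ by at most one attachment and $2h$ edges of $H$. Also, $a(u)$ is joined to each vertex of its bank by at most $h$ edges of $H$. All these edges have already been scanned, so none is heavier than a later bridge.

\paragraph{The graph $G^*$.} It consists of $H$, the attachments, and an edge $a(u)a(v)$ of weight $w(uv)$ for every bridge $uv$ with $a(u)\ne a(v)$. The endpoints of any edge $e$ of $G$ are joined in $G^*$ by at most $4h+3$ edges of weight at most $w(e)$. This proves the first property.

For the second, an edge of $H$ is hosted by its owner and an attachment by its client. Their tickets are single ports or empty. The remaining edges of $F$ join leaders. At most $L$ of them are oriented out of a given leader, and we host them at distinct vertices of its bank. Banks are disjoint, so each vertex hosts at most $2+1+1$ edges.

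If $e$ arises from a bridge, its host is joined to either endpoint by a walk in $G$ that consists of at most $5h$ edges of $H$, two attachments and the bridge. All have weight at most $w(e)$. The ticket lists the hops in $H$ as above and gives the other three ports explicitly. It has $O(h^2+\log n)=O(\log n)$ bits and costs $O(h^2)\,w(e)$.\qed
\end{proof}

\section{Navigating Many Trees}\label{sec:trees}
Let ${\cal T}$ be a family of rooted trees in $G^*$, with every vertex in at most $K\le L$ of them. Each vertex keeps a list of its trees, and refers to a tree by its {\em index} in that list. Each $T\in{\cal T}$ comes with two positive integer functions on its vertices: a {\em priority} $\omega_T$ with total $\omega(T)\le n^{O(1)}$, and a {\em capacity} $\kappa_T=O(\log n)$ with total $\kappa(T)$.

\begin{theorem}\label{thm:trees}
With $O(\log n+Kh+\sum_{T\ni v}\kappa_T(v))$ bits at each vertex $v$, and headers of $O(\log n)$ bits, the following operations can be performed from any vertex of any $T\in{\cal T}$, given the index of $T$ there.
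\begin{itemize}
\item {\em Go:} move to the vertex of $T$ with a given {\em address}. Every vertex $v$ of $T$ has an address of $O(h+\log(\omega(T)/\omega_T(v)))$ bits.
\item {\em Locate:} compute an $O(\log n)$-bit address of the starting vertex.
\item {\em Read:} obtain $O(\log n)$ consecutive bits of a string $\sigma_T$. This string is arbitrary, has at most $\kappa(T)/8$ bits, and may be chosen after the addresses are fixed.
\end{itemize}
Each operation ends at a vertex of $T$, knowing the index of $T$ there. If $T$ has depth at most $D$ and edge weights at most $W$, the cost is $O(h^3D+h^2W\log n)$.
\end{theorem}

The proof occupies the rest of this section. Let $F$ be the union of the trees. Orient each edge from child to parent in one tree that contains it. The out-degree is at most $K$, so Theorem~\ref{thm:ports} provides hosts and tickets.

\subsection{Reducing the Degrees}
Let $T_x$ be the vertex set of the subtree of $T$ rooted at $x$. For an edge $e$ of $T$ at $x$, put $f_T(x,e)=1$ if $e$ leads to the parent of $x$, and $f_T(x,e)=|T_y|/|T_x|$ if it leads to a child $y$. For other edges put $f_T(x,e)=0$. Let $f(x,e)=\sum_Tf_T(x,e)$. Then $\sum_ef(x,e)\le2K$.

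For each vertex $x$ we build a rooted tree called its {\em switch}. The root is $x$, and there is a further node $(x,e)$ for every edge $e$ of $F$ at $x$. Divide these nodes into $O(\log n)$ classes according to $\lfloor\log w(e)\rfloor$. Arrange each class as a heap in nonincreasing order of $f(x,e)$. Then arrange the roots of the classes as a heap in increasing order of weight, and make its root the child of $x$. The switch has three properties.
\begin{itemize}
\item Every node has at most four children.
\item If $(x,e')$ is an ancestor of $(x,e)$, then $w(e')\le2w(e)$.
\item If $e\in T$, then $(x,e)$ is $O(h+\log(1/f_T(x,e)))$ steps below $x$.
\end{itemize}
The last property holds because $(x,e)$ has position at most $2K/f(x,e)$ in its class.

Form a graph $F^+$ from all the switches by adding an arc between $(x,e)$ and $(y,e)$ for every edge $e=xy$ of $F$. This arc has length $w(e)$, and so does the arc from $(x,e)$ to its parent in the switch. Degrees in $F^+$ are at most six.

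The data of node $x$ is kept at the vertex $x$, and that of $(x,e)$ at the host of $e$. So a vertex keeps at most nine nodes. An arc of length $\ell$ can be crossed in either direction with at most two tickets, through $x$, at cost $O(h^2)\,\ell$. For each of its arcs, a node stores these tickets, together with $O(1)$ bits that identify the target node and the arc at the other end. This takes $O(\log n)$ bits per vertex.

For an edge $e$ of $T$ from $x$ to its child $y$, consider the path in $F^+$ that goes from $x$ down to $(x,e)$, across to $(y,e)$, and up to $y$. It has $O(h+\log(|T_x|/|T_y|))$ arcs, each of length at most $2w(e)$. Let $T^+$ be the union of these paths and the root of $T$. It is a tree, since it consists of one subtree of each switch of a vertex of $T$, joined along the edges of $T$. We root it at the root of $T$. Along a downward path of $T$ the logarithms telescope, so $T^+$ has depth
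\begin{equation}\label{eq:depth}
D^+=O(hD+W\log n)~.
\end{equation}

Every node in the switch of $x$ has a field of $O(h)$ bits for each tree $T$ in the list of $x$. If the node belongs to $T^+$, the field marks its parent arc and child arcs. If one of these leads to the switch of $y$, it also gives the index of $T$ at $y$. A message can now move in $T^+$ while keeping track of the index, at $O(h^2)$ times the length traveled. The fields take $O(Kh)$ bits per vertex. We add $O(h)$ more bits to each field below.

\subsection{Addresses}
Call one child with the largest number of descendants {\em heavy}, and the other children {\em light}. With $\lambda=\lceil\log(9n)\rceil$, a downward path in $T^+$ enters at most $\lambda$ light children.

For an integer $0\le a\le n^{O(1)}$, take the least $j\ge0$ with $a\le2\lambda\cdot2^j$. Let ${\rm up}(a)$ and ${\rm down}(a)$ be $a$ rounded up and down to a multiple of $2^j$. Both can be written with $O(h)$ bits, and both differ from $a$ by at most $a/\lambda$.

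Extend $\omega_T$ by zero to the nodes $(x,e)$, and define from the leaves up
\[
A(u)={\rm up}(\omega_T(u))+\sum_{\text{light children }u'}{\rm up}(A(u'))+A(\text{heavy child})~,
\]
where the last term is zero at a leaf. Each priority is rounded at most $\lambda+1$ times, so
\[
A(\text{root})\le(1+1/\lambda)^{\lambda+1}\omega(T)\le4\omega(T)~.
\]
Give the root the integer range $[0,A(\text{root}))$. Each node splits the first $A(u)$ integers of its range into consecutive intervals, whose lengths are the summands above. The first interval consists of the addresses of $u$, and the others are the ranges of its children. The node stores the order of its children and all these lengths except the last. The last length is never needed.

For {\em Go}, climb to the root and then descend, keeping the offset of the address within the current range. At each node the stored lengths determine whether to stop, which child to enter, and what to subtract. For {\em Locate}, climb to the root starting with offset zero, and add the preceding lengths at each parent. Both operations travel $O(D^+)$ in $T^+$.

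A vertex $v$ has at least $\omega_T(v)$ consecutive addresses. One of them is divisible by $2^j$, where $j=\lfloor\log\omega_T(v)\rfloor$. It is described by $j$ and a quotient smaller than $8\omega(T)/\omega_T(v)$, which gives the stated length.

\subsection{Memory}
Give each vertex $v$ of $T$ a further $\kappa_T(v)$ bits, and each other node of $T^+$ one bit. List all these bits in preorder. Their number is $N\ge\kappa(T)$. Let $b=\lceil\log n\rceil$.

Any $b$ consecutive bits lie in at most $b$ nodes that are consecutive in preorder. Once the first is reached, they can be collected by continuing the depth-first traversal. This makes at most $b$ downward moves, each of length at most $2W$. Including the return to the root, it travels $O(D^++W\log n)$. If $N<b$, we store $\sigma_T$ from the beginning and read it all in this way.

Otherwise cut the bits into $\lfloor N/b\rfloor\ge N/(2b)$ blocks of $b$ bits. Let $\nu(u)=O(1)$ be the number of blocks that begin at $u$. The node stores $\nu(u)$ and where these blocks begin. Define
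\[
A'(u)=\nu(u)+\sum_{\text{light children }u'}{\rm down}(A'(u'))+A'(\text{heavy child})~,
\]
and store all summands except the last. Descend as in {\em Go}. Because we rounded down, an offset smaller than $A'(u)$ at $u$ either selects a block that begins at $u$, or passes to a child $u'$ with an offset smaller than $A'(u')$. So the integers in $[0,A'(\text{root}))$ lead to distinct blocks. Moreover,
\[
A'(\text{root})\ge(1-1/\lambda)^\lambda\lfloor N/b\rfloor\ge\frac N{8b}~.
\]
We write the successive $b$-bit pieces of $\sigma_T$ in these blocks. A {\em Read} fetches $O(1)$ of them.

Every operation thus travels $O(D^++W\log n)$ in $T^+$. By \eqref{eq:depth} its cost is $O(h^3D+h^2W\log n)$. This proves Theorem~\ref{thm:trees}.

\section{Small Space Name-Independent Routing}\label{sec:route}

\begin{theorem}\label{thm:tradeoff}
For any integer $4\le\Lambda\le\log n$, the graph $G$ has a name-independent routing scheme with stretch $O(\Lambda^2\log n\cdot(\log\log n)^4)$, tables of $O(\log n\cdot\log\log n/\log\Lambda)$ bits, and headers of $O(\log n)$ bits.
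\end{theorem}
Theorem~\ref{thm:main} follows by taking $\Lambda=\lceil\log^{\epsilon/3}n\rceil$, where we may assume $\epsilon\le1$.

\paragraph{Proof Overview:} A message that is within distance $r$ of its destination looks up the name in its current cell at scale $r$. The record leads it through the cell and then through one cover tree, to a vertex much closer to the destination. Repeating this reaches the destination. The sender does not know the right scale, and a dictionary cannot recognize a name that it does not hold. So the sender tries the scales in increasing order, and each failed attempt is undone.

\subsection{Construction}
From now on the metric $d$ and all balls refer to $G^*$. Put $r_i=\Lambda^i/2$ for every integer $i$. Let $I=O(\log n/\log\Lambda)$ be the least positive integer such that $r_I$ is at least the diameter. For a sufficiently large constant $C$, let $\rho_i=C\Lambda r_i\log n$. Let $c$ be the least positive integer with $\Lambda^c\ge8C\Lambda\log n$. Then $c=O(h/\log\Lambda)$, and
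\begin{equation}\label{eq:gap}
8\rho_i\le r_{i+c}\qquad\text{for all }i~.
\end{equation}
Write $\beta_j(v)=|B(v,r_j/2)|$. For $1\le i\le I$ define the masses
\[
m_i(v)=\left\lceil h+\log\frac{\beta_{i+c}(v)}{\beta_{i-c}(v)}\right\rceil=O(\log n)~.
\]

\paragraph{Trees.} Let $G_i$ consist of the edges of $G^*$ of weight at most $2r_i$. Balls of radius at most $2r_i$ are the same in $G_i$ and $G^*$. Apply Theorem~\ref{thm:partition} to $(G_i,m_i,r_i)$ to obtain the {\em cells of level $i$}, which we identify with their trees. Apply Theorem~\ref{thm:cover} to obtain the families ${\cal Z}_i$. For large enough $C$, all trees of level $i$ have depth at most $\rho_i$.

Let ${\cal T}$ consist of all these trees. Every vertex lies in $K=O(\log n/\log\Lambda)\le L$ of them. It tags each entry of its list with the level, and with a bit that says whether the tree is a cell.

\paragraph{Hubs.} For each $j$, go over the vertices in nonincreasing order of $\beta_j$. Declare $v$ a {\em $j$-hub} if $B(v,r_j/2)$ is disjoint from the corresponding balls of the earlier $j$-hubs. Then every vertex $t$ has a $j$-hub $p_j(t)$ with
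\begin{equation}\label{eq:hub}
d(t,p_j(t))\le r_j\qquad\text{and}\qquad\beta_j(p_j(t))\ge\beta_j(t)~.
\end{equation}
For $j\le0$ we have $r_j<1$, so $p_j(t)=t$.

\paragraph{Priorities.} Fix a level $i$, and let $j=i-c$. In a tree $Z\in{\cal Z}_i$, a $j$-hub $p$ has priority $1+\beta_j(p)$, and every other vertex has priority 1. In a cell $P$ of level $i$, all priorities start at 1. Then, for every $j$-hub $p\in B(P,2r_i)$, choose a vertex $y_P(p)$ of $P$ nearest to $p$ and add $\beta_j(p)$ to its priority. The balls of the hubs are disjoint, so
\begin{equation}\label{eq:priority}
\omega(Z)\le2|B(Z,r_i)|\qquad\text{and}\qquad\omega(P)\le2|B(P,3r_i)|~.
\end{equation}

\paragraph{Dictionaries.} The {\em keys} of a cell $P$ of level $i$ are the vertices of $B(P,r_i)$. For a key $t$, let $p=p_{i-c}(t)$ and $y=y_P(p)$. By \eqref{eq:hub}, $d(y,p)\le2r_i$. Choose a tree $Z\in{\cal Z}_i$ that contains $B(p,2r_i)$, and hence both $y$ and $p$. The {\em record} of $t$ in $P$ consists of
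\begin{itemize}
\item the short address of $y$ in $P$,
\item the index of $Z$ at $y$, and
\item the short address of $p$ in $Z$.
\end{itemize}
The string $\sigma_P$ is the dictionary of Lemma~\ref{lem:dict} that maps the name of each key to its record. The capacity of $v$ in $P$ is $C'm_i(v)$ for a large integer constant $C'$. In the cover trees all capacities are 1 and the strings are empty. We implement ${\cal T}$ by Theorem~\ref{thm:trees}. Every vertex also stores its name and the parameters of the scheme.

\paragraph{Bounding the Size of the Tables:} Consider the record of $t$ in $P$. Both $P$ and $Z$ have diameter at most $2\rho_i$ and contain a vertex within $r_i$ of $t$. So both sets in \eqref{eq:priority} lie in $B(t,4\rho_i)$. By \eqref{eq:gap}, both total priorities are at most $2\beta_{i+c}(t)$. By \eqref{eq:hub}, the priorities of $y$ in $P$ and of $p$ in $Z$ are at least $\beta_{i-c}(t)$. The record therefore has $O(m_i(t))$ bits. By Theorem~\ref{thm:partition}, the dictionary has
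\[
O\big(m_i(B(P,r_i))\big)=O\big(m_i(P)\big)
\]
bits, and it fits when $C'$ is large enough.

The logarithms in the masses telescope, so for every vertex $v$,
\[
\sum_{i=1}^Im_i(v)\le I(h+1)+2c\log n=O\Big(\frac{h\log n}{\log\Lambda}\Big)~.
\]
The terms $\log n$ and $Kh$ in Theorem~\ref{thm:trees} satisfy the same bound, as required.

\subsection{Routing a Message}
Let $\tau$ be a name. The procedure $\texttt{Step}(i,\tau)$, started at $x$, looks up $\tau$ in the dictionary of the level $i$ cell $P$ that contains $x$. By Lemma~\ref{lem:dict}, it always obtains the record of some key of $P$. Following this record, it goes to $y$ in $P$ and then to $p$ in $Z$.

The procedure $\texttt{Descend}(i,\tau)$ runs $\texttt{Step}(j,\tau)$ for $j=i,i-c,i-2c,\dots$, as long as $j\ge1$. Put $\Gamma=h^3\Lambda\log n$.

\begin{lemma}\label{lem:descend}
Let $i\le I$. Started at $x$, the procedure $\texttt{Descend}(i,\tau)$ costs $O(\Gamma r_i)$ and ends within distance $8\rho_i$ of $x$. If $\tau$ is the name of a vertex $t$ with $d(x,t)\le r_i$, then it ends at $t$.
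\end{lemma}
\begin{proof}
A step of level $j$ performs $O(1)$ operations of Theorem~\ref{thm:trees}, in trees with $D\le\rho_j$ and $W\le2r_j$. So it costs $O(\Gamma r_j)$. It ends within $2\rho_j+2r_j\le4\rho_j$ of where it began. Both bounds decrease geometrically along the descent.

If a step of level $j$ begins within $r_j$ of $t$, then $t$ is a key of the cell. The step ends at $p_{j-c}(t)$, which is within $r_{j-c}$ of $t$. By induction, the descent ends within $r_j$ of $t$ for some $j\le0$. All distances between distinct vertices are at least 1, so it ends at $t$.\qed
\end{proof}

A sender $s$ whose name is not $\tau$ runs Algorithm~\ref{alg:route}.

\begin{algorithm}
\caption{$\texttt{Route}(\tau)$, started at $s$}\label{alg:route}
\begin{algorithmic}[1]
\FOR{$i=1,\dots,I$}
\STATE Run $\texttt{Step}(i,\tau)$, and let $P,y,Z,p$ be the objects that it uses. On the way, use {\em Locate} to save an address of $s$ in $P$ and an address of $y$ in $Z$. Save also the name of $p$ and the index of $Z$ at $p$.
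\STATE Run $\texttt{Descend}(i-c,\tau)$.
\STATE If the current vertex is named $\tau$, deliver the message and stop.
\STATE Run $\texttt{Descend}(i,\text{name of }p)$.
\STATE Go to $y$ in $Z$, and then go to $s$ in $P$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

We first check that a failed iteration returns to $s$. Line 3 starts at $p$. By Lemma~\ref{lem:descend} and \eqref{eq:gap}, it ends within $8\rho_{i-c}\le r_i$ of $p$, whatever records it encounters. The lemma then shows that line 5 ends at $p$. Line 6 uses the saved information to reach $s$; the index of $P$ at $y$ is found from the tags.

Lines 2 and 3 together perform $\texttt{Descend}(i,\tau)$ from $s$. Let $t$ be the vertex named $\tau$, and let $i$ be the least level with $d(s,t)\le r_i$. The message is delivered in iteration $i$ at the latest. Since $d(s,t)\ge1>r_0$, we have $r_i\le\Lambda\,d(s,t)$. Iteration $j$ costs $O(\Gamma r_j)$, so by Theorem~\ref{thm:ports} the length of the whole route is
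\[
O(\Gamma r_i)=O(\Gamma\Lambda)\,d(s,t)=O(h^4\Lambda^2\log n)\,d_G(s,t)~.
\]

At any moment the header holds $O(1)$ names, addresses, indices, counters and tickets, one record, and the working space of one dictionary query. The procedures are nested to constant depth. So the header has $O(\log n)$ bits. This proves Theorem~\ref{thm:tradeoff}.

\paragraph{Construction Time:} Algorithm~\ref{alg:partition} makes polynomially many moves, because $M=O(n\log n)$. The covers succeed with probability at least $1-2/n$, and their properties can be checked. The hash functions are found in randomized polynomial time, and the remaining steps are greedy or explicit.

\paragraph{Remark:} The proof uses $n$ only as an upper bound on the number of vertices, with weights and names polynomial in it. For weights in $[1,\Delta]$, the space and stretch bounds therefore hold with $n\Delta$ in place of $n$.

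\section{Conclusions}
A constant number of words per vertex is enough to route by name in a general graph with stretch $O(\log^{1+\epsilon}n)$. Two questions remain. The first is the exact stretch for tables of $O(\log n)$ bits, which lies between $\Omega(\log n/\log\log n)$ and our bound. The second is whether the same guarantees hold for arbitrary edge weights, with no dependence on $\Delta$.

\end{document}
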